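# Convex minimization with little memory: a square-root improvement of the query exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give randomized algorithms for minimizing a Lipschitz convex function in dimension $d$ to accuracy $\epsilon$. Put $L=\log(d/\epsilon)$. With $(dL)^{O(p)}$ queries they use $O((d+d^2/p^2)L)$ bits, compared with $O(d^2L/p)$ for the recursive cutting planes of Blanchard, Zhang and Jaillet. With the optimal $O(dL)$ bits, $\exp(O(\sqrt{L\log(dL)}))$ queries suffice. In particular, gradient descent is not Pareto-optimal once $\epsilon\le d^{-C}$, for an absolute constant $C$.

## 1. Results

Let $f$ be convex and 1-Lipschitz on the unit ball of $\mathbb R^d$, normalized so that $|f|\le1$. We seek $x$ with $f(x)\le f^*+\epsilon$, where $f^*=\min f$. Throughout, $d\ge2$, $\epsilon\le d^{-1/2}$, logarithms are binary, and $L=\log(d/\epsilon)=\Theta(\log(1/\epsilon))$.

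### Previous results

Gradient descent uses $O(\epsilon^{-2})$ queries and $O(dL)$ bits, and $\Omega(dL)$ bits are necessary [WS]. For each $p\le d$, the main theorem of Blanchard, Zhang and Jaillet [BZJ] gives
$$O(d^2L/p)\text{ bits}\qquad\text{and}\qquad O\big((CdL/p)^p\big)\text{ queries}.$$
These remain the best known trade-offs; see the accounts in [MNS, YB]. Lower bounds for minimization, beginning with [MSSV], are polynomial. The best for randomized $M$-bit algorithms is $\tilde\Omega(d^2/\sqrt M)$ [MNS].

Both algorithms also solve the feasibility problem with a separation oracle ([BZJ] assumes that repeated queries receive the same answer). If the oracle may change its answers over time, feasibility has much stronger lower bounds. With $O(dL)$ bits it needs $\epsilon^{-2+o(1)}$ queries when $\epsilon\ge e^{-d^{o(1)}}$ [B], and $(dL)^{\tilde\Omega(d^{1/8})}$ queries when $\epsilon\le e^{-d}$ [YB].

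### What is new

As in the stronger model of [BZJ], memory includes all workspace. Random bits that are reused must be stored. We use only the values of $f$, rounded deterministically to $O(L)$ bits.

**Theorem 1.** There are randomized algorithms that return an $\epsilon$-minimizer with probability at least $0.99$ and have the following worst-case costs.

- **(A)** $O(dL)$ bits and $\exp\big(O(\sqrt{L\log(dL)})\big)$ queries.
- **(B)** For any integer $1\le p\le d$: $O\big((d+d^2/p^2)L\big)$ bits and $(dL)^{O(p)}$ queries.

The running times obey the same bounds as the query counts.

Let $\kappa=\min\{d,L/\log(dL)\}$. At optimal memory, the best previous bound was $(dL)^{\Theta(\kappa)}$. Theorem 1 gives $(dL)^{O(\sqrt\kappa)}$ at every accuracy.

| Memory | Accuracy | Previous queries | Theorem 1 |
|---|---|---|---|
| $O(dL)$ | $\epsilon=d^{-K}$, $1\le K\le d$ | $d^{\Theta(K)}$ | $d^{O(\sqrt K)}$ |
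| $O(dL)$ | $\epsilon\le d^{-d}$ | $L^{\Theta(d)}$ | $L^{O(\sqrt d)}$ |
| $O(d^{1+\delta}L)$, $0\le\delta\le1$ | $\epsilon\le d^{-d}$ | $L^{\Theta(d^{1-\delta})}$ | $L^{O(d^{(1-\delta)/2})}$ |

The second row answers, for randomized minimization, the question in [BZJ] of whether the dependence $\log^d(1/\epsilon)$ is necessary: it is not.

Part (A) also separates minimization from feasibility. At $\epsilon=d^{-\log d}$ and optimal memory, minimization takes $\epsilon^{-o(1)}$ queries, whereas feasibility in the model of [B] takes $\epsilon^{-2+o(1)}$.

**Scope.** Unlike [BZJ], our algorithms are randomized and rely on function values. We claim no improvement for arbitrary separation oracles. The constants in our exponents are large and have not been optimized.

### Idea

We change coordinates until a sublevel set is well rounded. Each change is a matrix built from about $d$ gradients, which we cannot afford to store. We choose gradients whose *query points* have a short joint description, and recompute them on demand.

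A *short step* (Section 4) finds one point whose pseudorandom neighbours reveal all thin directions at once. Finding these neighbours is expensive, but revisiting them is cheap, and only the latter cost multiplies through the recursion. This gives (A). A *long step* (Section 5) crosses any range of scales containing at most $k$ axes of the body, and gives (B).

Recomputation in place of storage comes from [BZJ]. Alternating a first-order method with rescaling is in the spirit of [DV]. Other borrowed tools are credited where used.

## 2. Conventions and tools

Put $n=d+1$ and let $B$ be the unit ball of $\mathbb R^n$. We use parameters
$$q=2^\ell\ge C_1(nL)^3,\qquad \ell=O(L),\qquad \rho=q^{200},$$
where $\ell$ is an integer and $C_1$ is a large absolute constant. *Likely* means with probability $1-O(1/q)$. If a failure would push the algorithm past a stated resource bound, it aborts. A *$b$-bit* number is a multiple of $2^{-b}$ of magnitude at most $2^b$; vectors and matrices are treated entrywise. Always $b\ge\ell$.

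**John's theorem** [J]. Every convex body $K\subset\mathbb R^n$ satisfies $a+HB\subseteq K\subseteq a+nHB$ for some $a$ and symmetric positive definite $H$. If $K=-K$, one may take $a=0$ and replace $n$ by $\sqrt n$.

**Gauges.** If $B\subseteq K$, the gauge $F(v)=\inf\{t>0:v\in tK\}$ is sublinear and 1-Lipschitz. A subgradient $\gamma$ at $z$ satisfies $\gamma\cdot v\le F(v)$ for all $v$, with equality at $v=z$.

A *$b$-test* for $K$ deterministically decides whether a $b$-bit point $v$ lies in $K$. It may err only within distance $2^{-b}$ of $\partial K$. Thus "in" implies $F(v)\le1+2^{-b}$, and "out" implies $F(v)\ge1-2^{-b}$. Bisection along a ray therefore evaluates $F$ at a $b$-bit point, within $2^{-b}$, using $O(b)$ many $O(b)$-tests.

**Gaussians.** Let $\varphi$ be the standard normal quantile function. If $\xi$ is uniform on $\{0,\dots,\nu-1\}$ and $U$ is independently uniform on $[0,1]$, then $Z=\varphi((\xi+U)/\nu)$ is standard normal. The algorithm uses $\hat Z$, the value $\varphi((\xi+\frac12)/\nu)$ computed within $1/\nu$. Bisection and Taylor series give it in $O(\log\nu)$ bits and $(\log\nu)^{O(1)}$ time.

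Since $\varphi'(t)\le2/\min(t,1-t)$, we have $|\hat Z-Z|=O(\nu^{-1/2})$ except with probability $O(\nu^{-1/2})$. Taking $\nu=q^{O(1)}$, we may analyze exact Gaussians while storing $O(\ell)$ bits per coordinate.

The next three lemmas are versions of known facts; compare [LNY], [FKM] and [LSV], respectively.

**Lemma 2.** Suppose a subroutine supplies the entries of a $b$-bit square matrix $M$ of order at most $n$. Then $\det M$ can be computed exactly with $O(nb)$ bits and $(nb)^{O(1)}$ steps and calls. By Cramer's rule, so can any coordinate of $M^{-1}v$, for invertible $M$ and $b$-bit $v$.

*Proof.* After clearing denominators, the determinant is an integer of $O(nb)$ bits. For a prime $\pi>n$, compute $\operatorname{tr}(M^j)\bmod\pi$ for $j\le n$ by repeated matrix–vector products, holding $O(n)$ residues. Newton's identities give $\det M\bmod\pi$. The first $O(nb)$ primes above $n$ have $O(b)$ bits each. Combine the residues one at a time by the Chinese remainder theorem. ∎

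**Lemma 3.** Let $Q\ge\max(m,16)$ be a power of two. Let $G:\mathbb R^m\to\mathbb R$ be convex, $Q$-Lipschitz on $[-2Q,2Q]^m$, and satisfy $|G(0)|\le Q$. Suppose each evaluation of $G$ is accurate to $Q^{-10}$ except with probability $Q^{-13}$. With $Q^{O(1)}$ steps and evaluations, and $O(m\log Q)$ bits, one finds an $O(\log Q)$-bit point $x$ such that
$$G(x)\le\min_{[-Q,Q]^m}G+1/Q$$
with probability $1-O(1/Q)$.

*Proof.* Let $h=Q^{-4}$ and $\bar G(x)=\mathbb E\,G(x+hU)$, with $U$ uniform on $[-\frac12,\frac12]^m$. On $[-Q,Q]^m$ we have $|\bar G-G|\le Q^{-2}$. Let $U^{i,\pm}$ be $U$ with coordinate $i$ set to $\pm\frac12$. The quotients
$$\big(G(x+hU^{i,+})-G(x+hU^{i,-})\big)/h$$
form an unbiased estimate of $\nabla\bar G(x)$ of norm at most $Q^{3/2}$. Using $O(\log Q)$-bit numbers we compute this vector within $Q^{-4}$.

Run projected stochastic gradient descent from $0$ for $Q^{10}$ steps of size $Q^{-5}$. If evaluations never fail, the standard regret inequality bounds the expected suboptimality of the average iterate by
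$$O\big(Q^3/(Q^{-5}Q^{10})+Q^{-5}Q^3+Q^{-4}Q^{3/2}+Q^{-2}\big)=O(Q^{-2}).$$
Apply Markov's inequality, and a union bound over the at most $2Q^{11}$ evaluations. ∎

For convex 1-Lipschitz $F$ and a step $\delta>0$, put $D_e^\pm(z)=\pm(F(z\pm\delta e)-F(z))/\delta$. These quotients are $(2/\delta)$-Lipschitz in $z$. By convexity, every subgradient $\gamma$ at a point within distance $\sigma$ of $z$ satisfies
$$D_e^-(z)-2\sigma/\delta\le\gamma\cdot e\le D_e^+(z)+2\sigma/\delta.\tag{1}$$

**Lemma 4.** Let $F$ be convex and 1-Lipschitz on $\mathbb R^n$. Fix a point $z$, an $n\times m$ matrix $V$ with $m\le n$ and $\|V\|\le1$, and a power of two $\eta\le1/q$. Draw $\xi$ uniformly from $[0,\eta]^m$ and truncate it to multiples of $\eta^9$. Let $\hat\gamma$ be the vector of forward quotients at $z+V\xi$ along the columns of $V$, with step $\eta^5$ and values accurate to $\eta^8$.

With probability at least $1-\eta$, every subgradient $\gamma$ at every point within $\eta^8$ of $z+V\xi$ satisfies $\|\hat\gamma-V^\top\gamma\|\le\eta$.

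*Proof.* Along a column direction, $D^-(t)=D^+(t-\eta^5)$ and $|D^+|\le1$. Hence $D^+-D^-\ge0$ has mean at most $2\eta^4$ on any interval of length $\eta$. By Markov's inequality, with probability at least $1-\eta$ the $m$ gaps at the untruncated point sum to at most $\eta^2$. By (1), the error is then at most $\eta^2+8m\eta^3\le\eta$. ∎

## 3. Chains of implicit maps

In Sections 3–5, fix a convex body $K_0$ with $B\subseteq K_0\subseteq RB$, where $R=2^{O(L)}$ is a power of two. The *base bodies* are $K_0$ and
$$S_t=K_0\cap(-K_0)\cap tB,\qquad t=1,2,4,\dots,2R.$$
We assume that, for $b=O(L)$, they have $b$-tests using $O(nL)$ bits and $(nL)^{O(1)}$ time. Section 6 supplies these tests.

A *chain* is a sequence of affine bijections $\mathcal A_1,\dots,\mathcal A_m$, each with a stored *record* and a *weight* $b_j\ge\ell$. Write $\mathcal B_j=\mathcal A_1\circ\dots\circ\mathcal A_j$, with $\mathcal B_0$ the identity and $\mathcal B=\mathcal B_m$. We require:

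1. $\mathcal A_j$ and $\mathcal A_j^{-1}$ are $2^{b_j}$-Lipschitz, and $\|\mathcal A_j0\|\le2^{b_j}$.
2. For $b\ge b_j$ and $b$-bit $v$, a deterministic procedure computes $\mathcal A_jv$ within $2^{-b}$ from the record, using $O(nb)$ bits and $(nb)^{O(1)}$ steps. A step may be an $O(b_j)$-test for $\mathcal B_{j-1}^{-1}K$, where $K$ is a base body.

The precision of the tests in condition 2 does not depend on $b$. The chain *rounds* $K$ if $B\subseteq\mathcal B^{-1}K\subseteq\rho B$.

**Lemma 5.** Suppose $\sum_jb_j=O(L)$ and $b=O(L)$. For any base body $K$, a $b$-test for $\mathcal B^{-1}K$ takes $(nL)^{O(m+1)}$ time and $O(nL)$ bits beyond the records. The same bounds hold for evaluating $\mathcal B$ at a $b$-bit point within $2^{-b}$.

*Proof.* Put $\beta_i=b_1+\dots+b_i$. To test $v$ for membership in $\mathcal B_i^{-1}K$, set $v_i=v$. For $j=i,\dots,1$, compute $v_{j-1}$ with
$$\|v_{j-1}-\mathcal A_jv_j\|\le 2^{-b}\,4^{-(i-j+1)}\,2^{-(\beta_i-\beta_{j-1})},$$
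and discard $v_j$. Pulling the errors back gives $\|\mathcal B_i^{-1}v_0-v\|\le2^{-b}/3$. Now test $v_0$ for membership in $K$ with tolerance at most $2^{-b-\beta_i-1}$. The answer is correct for $v$ unless $v$ is within $2^{-b}$ of the boundary. The same descent, with $b+\beta_i$ in place of $b$, evaluates $\mathcal B_iv$ within $2^{-b}$.

*Time.* The maximal time $\tau_i$ at level $i$ satisfies $\tau_i\le(nL)^{O(1)}(1+\sum_{j<i}\tau_j)$. Hence $\tau_m\le(nL)^{O(m+1)}$.

*Memory.* While applying $\mathcal A_j$, this call holds $O(n(b+b_j+\dots+b_i))$ bits. It calls only level $j-1$, at precision $O(b_j)$. The index intervals $[j,i]$ of the calls on the stack are therefore disjoint. Each weight is charged at most once inside an interval and once as the precision of the next call. The stack thus holds $O(n(b+\beta_m))$ bits, and the one active base test adds $O(nL)$. ∎

## 4. The short step

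In this section, an *evaluation* computes the gauge deterministically at an $O(\ell)$-bit point, within a sufficiently small fixed power of $1/q$.

**Proposition 6.** Let $B\subseteq K\subseteq\rho B$ be a convex body with gauge $F$. With $q^{O(1)}$ steps and evaluations, and $O(n\ell)$ bits, one can construct an $O(n\ell)$-bit record of an affine bijection $\mathcal A$ such that likely:

- (a) $\mathcal A^{-1}K$ contains $B$ and has diameter at most $\rho/q$.
- (b) $\mathcal A$ and $\mathcal A^{-1}$ are $\rho$-Lipschitz, and $\|\mathcal A0\|\le\rho$.
- (c) For $b$-bit $v$, one can deterministically compute $\mathcal Av$ within $2^{-b}$ using $O(nb)$ bits and $(nb)^{O(1)}$ steps and evaluations.

*Proof.* Set $r=q^{12}$ and $N=qr^8=q^{97}$. Take $a,H$ from John's theorem; they are used only in the analysis. Both $2B$ and $K$ lie in $K-K\subseteq2nHB$, so
$$\|H^{-1}\|\le n,\qquad\|H^{-1}v\|\le2nF(v).\tag{2}$$
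Define the width $\omega(g)=\max_{v\in K-K}|g\cdot v|$. It is a norm, bounded by both $2\rho\|g\|$ and $2n\|Hg\|$.

**Step 1: choose a centre.** Let $Z$ be a standard Gaussian vector, and put
$$\bar F(x)=\mathbb E\,F(x+Z),\qquad\Phi(x)=\bar F(x)+\frac{\|x\|^2}{2\rho^2}.$$
The function $\bar F$ is smooth and convex, with $F\le\bar F$ and $\bar F(0)\le\sqrt n$. Gaussian integration by parts gives
$$w^\top\nabla^2\bar F(x)w=\mathbb E\big[(w\cdot Z)(w\cdot\nabla F(x+Z))\big]\le\|w\|^2.\tag{3}$$

Draw an independent standard Gaussian vector $y$. Let $(x,x')$ be the minimizer of the $\rho^{-2}$-strongly convex function
$$\Psi_y(x,x')=\Phi(x)+\Phi(x')+\tfrac12\|(x-x')/r-y\|^2.$$
Put $\mu=2\sqrt n+\|y\|^2/2$. Comparison with $(0,0)$ gives
$$F(x)+F(x')\le\mu,\qquad\|x\|+\|x'\|\le\rho\mu.\tag{4}$$
With $u=x-x'$, the optimality conditions are
$$\nabla\Phi(x)=\lambda=-\nabla\Phi(x'),\qquad y=r\lambda+u/r.\tag{5}$$
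Finally, let $g=\nabla F(x+Z)$ and $\Sigma=\mathbb E_Z[gg^\top]$.

**Step 2: the gradients near $x$ see every thin direction.** Let $A=\nabla^2\Phi(x)$, $A'=\nabla^2\Phi(x')$ and $\bar A=(A^{-1}+A'^{-1})^{-1}\preceq A$. By the implicit function theorem, $u$ is a smooth function of $y$. Differentiating (5) gives $d\lambda=\bar A\,du$, and hence
$$\partial u/\partial y=rJ,\qquad J=(I+r^2\bar A)^{-1},\qquad 0\prec J\preceq I.$$
Integration by parts in $y$ gives $r\,\mathbb EJ=\mathbb E[uy^\top]$. By (2) and (4),
$$\mathbb E\operatorname{tr}(H^{-1}JH^{-1})=\frac1r\,\mathbb E\big[(H^{-1}u)\cdot(H^{-1}y)\big]\le\frac{2n^2}r\,\mathbb E[\mu\|y\|]=O(q^4/r).$$
By Markov's inequality, likely $H^{-1}JH^{-1}\preceq(q^5/r)I=q^{-7}I$. Inverting gives $H^{-2}\preceq q^{-7}J^{-1}\preceq q^{-7}(I+r^2A)$.

By (3) and Cauchy–Schwarz,
$$r^2w^\top Aw\le(r/\rho)^2\|w\|^2+r^2\|w\|\sqrt{w^\top\Sigma w}\le\|w\|^2+r^4w^\top\Sigma w.$$
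So likely
$$H^{-2}\preceq q^{-7}(2I+r^4\Sigma).\tag{6}$$

**Step 3: these gradients have small width on average.** Fix $y$ and $v\in K$. Every gradient of $F$ has inner product at most 1 with $v$. By (5) and (4),
$$\mathbb E_Z[g\cdot v]=-\nabla\bar F(x')\cdot v-(x+x')\cdot v/\rho^2\ge-1-\mu.$$
Since $|t|\le2-t$ for $t\le1$, we get $\mathbb E_Z|g\cdot v|\le\mu+3$. Applying this to the points $a\pm He_i$ gives $\mathbb E_Z\|Hg\|\le n(\mu+3)$. Therefore
$$\mathbb E_{y,Z}\,\omega(g)=O(n^3).\tag{7}$$

**Step 4: sample from a short seed.** Likely $\|y\|\le q$. Apply Lemma 3 to $\Psi_y$ with $Q=\rho^{11}$; by (4), the cube contains the minimizer. By Chebyshev's inequality, averaging $q^{O(1)}$ samples evaluates $\bar F$ as accurately as the lemma requires. Strong convexity then likely gives an $O(\ell)$-bit point $\hat x$ with $\|\hat x-x\|\le\rho^{-4}$.

We use two-point sampling [CG]. Take a prime $\nu\in[\rho^{10},2\rho^{10}]$ and independent uniform vectors $s,s'\in\mathbb Z_\nu^n$. The vectors $s+js'$, for $1\le j\le N$, are uniform and pairwise independent. As in Section 2, they yield pairwise independent standard Gaussian vectors $Z_j$, independent of $y$. The approximations $\hat Z_j$ are computable from $(s,s',j)$, and likely $\|\hat Z_j-Z_j\|\le\rho^{-4}$ for all $j$.

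Put $g_j=\nabla F(x+Z_j)$. Pairwise independence gives $\mathbb E\|\frac1N\sum_jg_jg_j^\top-\Sigma\|_{\rm Frob}^2\le1/N$. With (7) and Markov's inequality, likely
$$\Big\|\frac1N\sum_jg_jg_j^\top-\Sigma\Big\|\le r^{-4},\qquad\sum_j\omega(g_j)\le Nq^4.\tag{8}$$

Let $z_j=\hat x+\hat Z_j$. Let $\hat g_j$ be the vector of computed forward quotients at $z_j$, with step $\delta=\rho^{-2}$ and values accurate to $\rho^{-4}$. It is an $O(\ell)$-bit vector that can be reproduced *exactly* from $(\hat x,s,s',j)$.

By (3), each gap $(D_{e_i}^+-D_{e_i}^-)(x+Z_j)$ has mean at most $\delta$. So likely all $nN$ gaps sum to at most $qnN\delta$. Since $qnN\delta+12n\rho^{-2}\le1/\rho$, inequality (1) gives
$$\|\hat g_j-\gamma\|\le1/\rho\quad\text{for every subgradient $\gamma$ at a point within $3\rho^{-4}$ of }x+Z_j.\tag{9}$$
This covers $g_j$ and all subgradients at points within $\rho^{-4}$ of $z_j$. In particular $\|\hat g_j\|\le2$, and (8) yields
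$$r^4\Sigma\preceq2I+\frac{r^4}N\sum_j\hat g_j\hat g_j^\top,\qquad\sum_j\omega(\hat g_j)\le N(q^4+2).\tag{10}$$

**Step 5: keep $O(n)$ samples.** We use a deterministic form of online row selection [CMP]. Start with $T=I$ and scan $j=1,\dots,N$. Accept $j$, and add $r^5\hat g_j\hat g_j^\top$ to $T$, if doing so multiplies $\det T$ by more than $1+r$. Equivalently, accept if $\hat g_j^\top T^{-1}\hat g_j>r^{-4}$. Only the accepted indices are stored. Entries of $T$ are recomputed when needed, and Lemma 2 makes each comparison exactly.

At all times $\det T\le(1+4Nr^5)^n\le r^{14n}$, so at most $14n$ indices are accepted. Each accepted index has $\|\hat g_j\|>r^{-2}$.

The final $T$ satisfies $r^4\hat g_j\hat g_j^\top\preceq T$ for every $j$. This is immediate for accepted indices. For rejected ones it held at the time of rejection, and $T$ only grows. By (6), (10) and $T\succeq I$,
$$H^{-2}\preceq q^{-7}(4I+T)\preceq q^{-6}T\preceq q^{-6}T^2.\tag{11}$$
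Thus $a+q^3T^{-1}B\subseteq K$. On the other hand, for $v\in K-K$, (10) gives
$$\|Tv\|\le2\rho+2r^5N(q^4+2)\le3\rho.\tag{12}$$

**Step 6: recentre.** The function $\Theta(o)=\max_{i,\pm}F(o\pm q^3T^{-1}e_i)$ is convex and 1-Lipschitz, and $\Theta(a)\le1$. Lemma 3, with $Q=\rho$, likely finds $o$ with $\Theta(o)\le2$. Then $K$ contains the points $\frac12o\pm\frac12q^3T^{-1}e_i$. Their convex hull contains $\frac12o+q^2T^{-1}B$, because $q\ge2\sqrt n$. Define
$$\mathcal Av=\tfrac12o+q^2T^{-1}v.$$

The record consists of $\hat x,\nu,s,s',o$ and the accepted indices, which is $O(n\ell)$ bits. We have $\mathcal AB\subseteq K$, and (12) bounds the diameter of $\mathcal A^{-1}K$ by $3\rho/q^2$. This proves (a). Part (b) follows from $I\preceq T\preceq r^{14}I$ and $\frac12o\in K$. Part (c) is Lemma 2. ∎

**Corollary 7.** Suppose a chain satisfies $B\subseteq\mathcal B^{-1}K\subseteq R'B$ for a base body $K$. Then at most $\log_qR'$ successful short steps extend it to a chain that rounds $K$. Each has weight $O(\ell)$. If $K=-K$ and the chain is linear, the new maps can be taken linear.

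*Proof.* Let $K'=\mathcal B^{-1}K$ and suppose $R'>\rho$. Apply Proposition 6 to $K'\cap\rho B$, whose gauge is the maximum of the gauge of $K'$ and $\|\cdot\|/\rho$. By convexity, $K'\subseteq(R'/\rho)(K'\cap\rho B)$. So $\mathcal A^{-1}K'$ contains $B$ and has diameter at most $R'/q$. Repeat.

A symmetric convex body that contains an ellipsoid also contains its centred translate. In the symmetric case we may therefore set $o=0$. ∎

## 5. The long step

Write $A\lesssim A'$ for $A\le q^{O(1)}A'$, with an absolute exponent. Let $\alpha_1,\dots,\alpha_n$ be the semi-axes of a centred ellipsoid $\mathcal E$ with $\mathcal E\subseteq S_R\subseteq\sqrt n\,\mathcal E$. The algorithm does not know them. Fix an integer $1\le k\le n$.

**Proposition 8.** Suppose a linear chain rounds $S_t$. Let $1\le\Lambda\le R/t$ be a power of two, put $b=\ell+\log\Lambda$, and let $F$ be the gauge of $\mathcal B^{-1}S_{\Lambda t}$. With $q^{O(1)}$ steps and tests, one can append two linear maps $U_1,U_2$ of weight $O(b)$. Their records and their construction use $O((n+k^2)b+nk\ell)$ bits, apart from the tests. Likely, $F_2=F\circ U_1\circ U_2$ satisfies:

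- (a) $\|w\|/\Lambda\lesssim F_2(w)\le\|w\|$ for all $w$.
- (b) If at most $k$ of the $\alpha_j$ lie in $(t,\Lambda t]$, then $F_2(w)\lesssim\|w\|/\Lambda$ for all $w$.

*Proof.* Put $\eta=q^{-C}/\Lambda$ for a sufficiently large absolute integer $C$. The exponents hidden in $\lesssim$ below do not depend on $C$.

**A common construction.** Let $G$ be a norm with
$$\|w\|/\Lambda\lesssim G(w)\le\|w\|,\tag{13}$$
and suppose a record specifies at most $14n$ points $z_j$. Draw and store one fresh shift $\xi$. Use it at every $z_j$ in Lemma 4, with $V=I$ and parameter $\eta^9$. Let $\Gamma$ have the resulting vectors as rows.

By a union bound, likely each row is within $\eta$ of a subgradient of $G$ at a point within $\eta^8$ of $z_j$. Since $G$ is symmetric and $\eta\|w\|\le G(w)$, this gives $\|\Gamma w\|\lesssim G(w)$.

Let $T=I+\Lambda^2\Gamma^\top\Gamma$, and let $T_j$ be its leading $j\times j$ block. Let $U$ be the upper triangular matrix whose $j$th column is $T_j^{-1}e_j/(e_j^\top T_j^{-1}e_j)^{1/2}$, padded with zeros. Then $U^\top TU=I$, that is,
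$$\|v\|^2=\|Uv\|^2+\Lambda^2\|\Gamma Uv\|^2.\tag{14}$$
The entries of $T$ are exactly reproducible using $O(b)$-tests. By Lemma 2, $U$ is therefore a valid chain map of weight $O(b)$. By (14), $G\circ U$ again satisfies (13).

Call a set *captured* if $G(w)\lesssim\|\Gamma w\|+\|w\|/\Lambda$ on it. By (14), this means that $G(Uv)\lesssim\|v\|/\Lambda$ whenever $Uv$ is in the set. We use the following observation twice.

$(*)$ Suppose $X$ is captured, and each $w\in W$ is a sum $x+y$ with $x\in X$, $\|y\|\lesssim\|w\|$ and $G(y)\lesssim\|y\|/\Lambda$. Then $W$ is captured.

Indeed,
$$G(w)\le G(x)+G(y)\lesssim\|\Gamma w\|+\|\Gamma y\|+\|x\|/\Lambda+G(y)\lesssim\|\Gamma w\|+\|w\|/\Lambda.$$

Since $S_t\subseteq S_{\Lambda t}\subseteq\Lambda S_t$, the norm $F$ satisfies (13). We apply the construction first to $F$, and then to $F_1=F\circ U_1$. This gives (a). It remains to choose the points so that (b) holds.

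**The first map.** Run Steps 1–5 of Proposition 6 with $q$ replaced by $\rho$, so that its other parameters become $r'=\rho^{12}$ and $\rho'=\rho^{200}$. Apply them to the norm $F'=\max(F,\|\cdot\|/\rho')$, and use the accepted points $z_j$.

Accepted gradients have norm greater than $r'^{-2}$. By (9), every subgradient of $F'$ at a point within $\rho'^{-4}$ of an accepted $z_j$ has norm greater than $1/\rho'$. Hence $F'=F$ on these neighbourhoods, and the rows of $\Gamma$ are within $2/\rho'$ of the accepted $\hat g_j$. By symmetry, $F'(w)\le\|H^{-1}w\|$ for the matrix $H$ of that run. So the bound $H^{-2}\preceq\rho^{-6}T$ in (11) gives
$$F(w)\le\rho^{-3}\big(2\|w\|+r'^{5/2}\|\Gamma w\|\big).\tag{15}$$

Let $X$ and $Y$ be the preimages under $\mathcal B$ of the spans of the axes of $\mathcal E$ with $\alpha_j\le t$ and $\alpha_j>\Lambda t$, respectively. Let $F_0$ be the gauge of $\mathcal B^{-1}S_t$, so that $\|w\|/\rho\le F_0(w)\le\|w\|$. The inclusions $\mathcal E\subseteq S_R\subseteq\sqrt n\,\mathcal E$ give three facts:

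- On $X$, we have $F\ge F_0/\sqrt n\ge\|\cdot\|/(\rho\sqrt n)$.
- On $Y$, we have $F=F_0/\Lambda\le\|\cdot\|/\Lambda$.
- For $x\in X$ and $y\in Y$, we have $F_0(y)\le\sqrt nF_0(x+y)$, because orthogonal projection onto a span of axes maps both $\mathcal E$ and $B$ into themselves. Hence $\|y\|\lesssim\|x+y\|$.

The first fact and (15) show that $X$ is captured. By $(*)$, so is $X+Y$. Under the hypothesis of (b), there is therefore a subspace $Y_1$ of codimension $k$ on which $F_1\lesssim\|\cdot\|/\Lambda$.

**The second map.** Store a matrix $V$ equal to $q^{-2}$ times a fresh $n\times k$ standard Gaussian matrix, with entrywise error at most $q^{-10}$. Likely $\|V\|\le1$.

Let the rows of $\Pi$ be an orthonormal basis of $Y_1^\perp$. Before scaling and rounding, $\Pi V$ is a square standard Gaussian matrix. The distance of each column from the span of the others is distributed as $|N(0,1)|$, so likely all these distances exceed $q^{-2}$. Hence $\|(\Pi V)^{-1}\|\le q^5$ after scaling and rounding. It follows that $\|Vv\|\gtrsim\|v\|$, and that every $w$ is a sum $Vv+y$ with $y\in Y_1$ and $\|y\|\lesssim\|w\|$. By $(*)$, it suffices to capture the range of $V$.

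We use the barycentric spanner procedure of [AK]. Maintain an explicit $k\times k$ matrix $M$, initially $I/\Lambda$. For $i=1,\dots,k$, do the following.

1. Let $v$ be the unit vector along $M^{-1}e_i$, and compute $\hat v$ within $\eta$ of it.
2. Apply Lemma 4 to $F_1$ at $V\hat v$, with matrix $V$, parameter $\eta$ and a fresh shift $\xi'$. Call the result $\hat\gamma$.
3. If replacing row $i$ of $M$ by $\hat\gamma$ at least doubles $|\det M|$, do so. Store $\hat v+\xi'\in\mathbb R^k$ with that row.

Repeat until a full pass makes no replacement. Rows have norm at most 2, so there are at most $k\log(2\Lambda)$ replacements. Likely all applications of Lemma 4 succeed.

A subgradient $\gamma$ of $F_1$ at $z$ has $\gamma\cdot z=F_1(z)$. Thus in item 2,
$$\hat\gamma\cdot v\ge F_1(Vv)-O(\sqrt k\,\eta)\ge F_1(Vv)/2.$$
The replacement would multiply the determinant by $\hat\gamma\cdot M^{-1}e_i$. At termination, therefore, $F_1(VM^{-1}e_i)\le4$ for all $i$. Hence $F_1(Vv)\le4\|Mv\|_1$ for all $v\in\mathbb R^k$.

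Take as points $z_j$ the images under $V$ of the stored vectors. Describing them takes $O(k^2b+nk\ell)$ bits. By Lemma 4, each row of $M$ is either an initial row or within $2\eta$ of a row of $\Gamma V$. So
$$F_1(Vv)\lesssim\|\Gamma Vv\|+\|v\|/\Lambda.$$
Thus the range of $V$ is captured, which proves (b). ∎

**Corollary 9.** With $O(n\log R)$ short and long steps, all assumed successful, one can construct a chain of $O(n/k)$ maps that rounds $S_R$. Its total weight is $O(L+\ell n/k)$. Its records and construction use $O\big((n+k^2)(L+\ell n/k)+n^2\ell\big)$ bits, apart from the tests.

*Proof.* The empty chain rounds $S_1=B$. Suppose the current chain rounds $S_t$, where $t<R$. Let $c$ be an integer bounding the exponents in Proposition 8(a) and (b).

Try $\Lambda=R/t,R/(2t),\dots,1$ in turn, discarding unsuccessful records. Accept the first trial in which all values $F_2(e_i)$, computed within $1/\Lambda$, are at most $2q^c/\Lambda$. Every $\Lambda$ that meets the hypothesis of (b) passes, and $\Lambda=1$ meets it. The accepted trial satisfies
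$$q^{-c}\|w\|/\Lambda\le F_2(w)\le q^{c+1}\|w\|/\Lambda.$$
Append the scaling by $\Lambda q^{-c-1}$. In the new coordinates, $S_{2\Lambda t}$ lies between $B$ and $2q^{2c+1}B$. By Corollary 7, $O(1)$ linear short steps round it. Replace $t$ by $2\Lambda t$ and continue until $t\ge R$.

In each round except the last, the value $2\Lambda$ was tried and rejected. So $(t,2\Lambda t]$ contains more than $k$ of the $\alpha_j$. These intervals are disjoint, so there are at most $n/k+1$ rounds. The quantities $\log(2\Lambda)$ sum to at most $\log(2R)=O(L)$. Summing the bounds of Propositions 6 and 8 proves the claim. ∎

## 6. Proof of Theorem 1

We shrink truncated epigraphs
$$P_i=\{(x,s):\|x\|\le1,\ f(x)\le s\le h_i\}\subset\mathbb R^n,\qquad\Delta_i=h_i-f^*.$$
Between phases we store only an $O(L)$-bit height $h_i\le3$ and an $O(L)$-bit point $c_i$. We maintain two invariants:

- **(I1)** $\Delta_i\le4\cdot2^{-i}$, and $P_i$ contains some ball of radius $4^{-i}$.
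- **(I2)** $c_i+E\subseteq P_i\subseteq c_i+16\rho E$ for some centred ellipsoid $E$, which is not stored.

Both hold for $h_0=3$, $c_0=(0,2)$ and $E=B$. After $\lceil\log(4/\epsilon)\rceil$ phases we have $\Delta_i\le\epsilon$, so the first $d$ coordinates of $c_i\in P_i$ form an $\epsilon$-minimizer.

### Base tests

Put $\theta=4^{-i}/(16\rho)$, $K_0=(P_i-c_i)/\theta$ and $R=8/\theta=2^{O(L)}$. The invariants give $\theta B\subseteq E$, and $P_i$ has diameter less than 8. Hence
$$B\subseteq K_0\subseteq RB,\qquad K_0\subseteq16\rho S_R.\tag{16}$$

To test $(x,s)\in P_i$, first check $\|x\|\le1$ and $s\le h_i$ exactly. Then obtain a value $\tilde f$ within $\tau$ of $f(x)$, and answer "in" if $\tilde f+\tau\le s$. An answer "in" is always correct. An answer "out" is wrong only within $2\tau$ of the boundary. With $\tau=2^{-O(L)}$, this gives the tests assumed in Section 3, using one query for $K_0$ and two for $S_t$.

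### Rounding

Let $\ell_0=\lceil\log(C_1(nL)^3)\rceil$.

*For (A),* take $\ell=\ell_0+\lceil\sqrt{L\log(nL)}\rceil$, which is $O(L)$. Corollary 7 rounds $K_0$ with $m=O(L/\ell)$ maps. Their total weight is $O(L)$, and their records take $O(nL)$ bits.

*For (B),* we may assume $p^2\ell_0\le L$, since otherwise (A) already uses only $(nL)^{O(p)}$ queries. Take $\ell=\ell_0$ and $k=\lceil n/p\rceil$. Round $S_R$ by Corollary 9. By (16) and Corollary 7, $O(1)$ further short steps round $K_0$. The chain has $m=O(p)$ maps and total weight $O(L+p\ell)=O(L)$. Since $\ell\le L/p^2$, its records and construction take
$$O\big((n+k^2)L+n^2\ell\big)=O\big((n+n^2/p^2)L\big)\text{ bits}.$$

### Halving the gap

Now $K=\mathcal B^{-1}K_0$ satisfies $B\subseteq K\subseteq\rho B$. Let $F$ be its gauge. The map $\mathcal Mv=c_i+\theta\mathcal Bv$ sends $K$ onto $P_i$.

The last coordinate $s(v)$ of $\mathcal Mv$ is affine, with some gradient $g$, and its range on $K$ is $[f^*,h_i]$. Thus
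$$2\|g\|\le\Delta_i\le2\rho\|g\|.$$
By (I1), $\Delta_i\ge2\cdot4^{-i}$, so $\|g\|\ge2^{-O(L)}$. Evaluating $s$ at $0,e_1,\dots,e_n$ by Lemma 5 therefore gives an $O(\ell)$-bit vector $\hat g$, of norm at most 1, within $\rho^{-2}$ of $g/\|g\|$.

Apply Lemma 3 with $Q=\rho^2$ to
$$G(v)=\hat g\cdot v+\rho\max(F(v)-1,0),$$
and call the result $v'$. The point $v''=v'/\max(1,F(v'))$ lies in $K$. Since $|\hat g\cdot v''|\le\rho$, likely
$$\hat g\cdot v''\le G(v')\le\min_{v\in K}\hat g\cdot v+\rho^{-2}.$$
Compute an $O(\ell)$-bit point $v$ within $\rho^{-2}$ of $(1-\rho^{-2})v''$. It lies in $K$ because $B\subseteq K$, and
$$s(v)-f^*\le(5/\rho)\|g\|\le\Delta_i/4.$$

Let $h'=\frac34s(v)+\frac14h_i$, so that $h'\le f^*+\frac7{16}\Delta_i$. Using Lemma 5, compute with $O(L)$-bit precision:

- a height $h_{i+1}\in[h',\,h'+4^{-i}/8]$;
- a point $c_{i+1}$ whose preimage $v^+=\mathcal M^{-1}c_{i+1}$ is within $1/8$ of $\frac34v$.

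The second is possible because $\mathcal M^{-1}$ is $2^{O(L)}$-Lipschitz. Then $\Delta_{i+1}\le\Delta_i/2$ and $P_{i+1}\supseteq\frac34\mathcal Mv+\frac14P_i$, which proves (I1). Also
$$v^++\tfrac18B\subseteq\tfrac34v+\tfrac14K\subseteq\mathcal M^{-1}P_{i+1}\subseteq K\subseteq v^++2\rho B,$$
which proves (I2). Discard the chain and begin the next phase.

### Totals

The algorithm makes $O(nL^2)$ calls to Proposition 6, Proposition 8 and Lemma 3. Each uses fresh randomness and, given the success of earlier calls, fails with probability $O(1/q)$. For large $C_1$, the total failure probability is at most $0.01$.

By Lemma 5, memory exceeds the amounts counted under "Rounding" by only $O(nL)$ bits. The total time, including queries, is $q^{O(1)}(nL)^{O(m+1)}$. For (A) this is
$$2^{O(\ell)}(nL)^{O(1+L/\ell)}=\exp\big(O(\sqrt{L\log(dL)})\big),$$
and for (B) it is $(dL)^{O(p)}$. ∎

## 7. What remains open

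We do not know whether Theorem 1 can be derandomized, or whether it extends to feasibility with an arbitrary time-consistent separation oracle. Woodworth and Srebro's question of whether near-linear memory allows polynomially many queries at superpolynomial accuracy [WS, Question 2] also remains open.
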